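\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\bP{{\bf P}}
\newcommand\eps{\varepsilon}
\newcommand\htop{h_{\mathrm{top}}}
\newcommand\dist{\operatorname{dist}}

\begin{document}

\title{Transcendence of $p$-adic topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the topological entropy of polynomials acting on the Berkovich projective line over $\C_p$. Favre and Rivera-Letelier proved that the entropy of a tame rational map is the logarithm of a weak Perron number. We show that, for every prime $p$, every sufficiently large real number is the entropy of a polynomial with coefficients in $\Q_p$. In particular, the entropy need not be the logarithm of an algebraic number. We also give explicit polynomials over $\Q$ whose entropy is not the logarithm of an algebraic integer. The proof expresses the entropy through a series whose digits record the itineraries of critical values, and then prescribes these itineraries, as DeMarco and Ghioca did for local canonical heights.
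\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and let $\C_p$ be the completion of an algebraic closure of $\Q_p$. A rational function $f\in\C_p(z)$ of degree $d\geq 2$ acts continuously on the Berkovich projective line,
$$f:\bP^1\to\bP^1,$$
and we are concerned with the possible values of its topological entropy $\htop(f)$. For a complex rational map the entropy is always $\log d$ \cite{Lyubich}. Favre and Rivera-Letelier \cite{FRL1} showed that the non-archimedean entropy lies between $0$ and $\log d$, that it vanishes exactly when $f$ has potential good reduction, and that intermediate values occur. The question of whether it is always the logarithm of an algebraic number goes back to their article. We answer it in the negative, already for polynomials over $\Q_p$.

\subsection{Algebraic values}
The examples of \cite{FRL1}, and the examples with branching Julia sets in \cite{BBC}, have algebraic $e^{\htop(f)}$. Hsia, Nie and Wu \cite{HNW} obtained weak Perron numbers for the entropy on compact Julia sets of subhyperbolic maps over discretely valued fields of characteristic $0$. Recall that a \emph{weak Perron number} is a positive algebraic integer at least as large as the modulus of each of its conjugates.

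The strongest general result known to us is again due to Favre and Rivera-Letelier \cite{FRL2}: if $f$ is \emph{tame}, then $e^{\htop(f)}$ is a weak Perron number. This covers every map over a field whose residue characteristic is $0$ or exceeds the degree. It leaves open the case of wild ramification.

\subsection{Arbitrary values}
Our main theorem says that, without tameness, there is no arithmetic restriction on large entropies.

\begin{theorem}\label{main}
For every prime $p$ there is a constant $h_p$ such that every real number $h\geq h_p$ is the topological entropy of a polynomial $f\in\Q_p[z]$ acting on $\bP^1$. Moreover, there is a single degree in which the entropies of polynomials in $\Q_p[z]$ fill an interval of positive length.
\end{theorem}

In particular, $e^{\htop(f)}$ can be transcendental. Integrality fails even for polynomials with rational coefficients.

\begin{theorem}\label{rational}
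For every prime $p$ there is a polynomial $f\in\Q[z]$ for which $e^{\htop(f)}$ is not an algebraic integer. For $p=2$ one may take
$$f(z)=2^{-8}(z-1)^2(z^2+z+1)^{18},\qquad e^{\htop(f)}=\frac{128}{3}\left(\frac{3}{10}\right)^{5/32}.$$
\end{theorem}

\subsection{Entropy and derivatives}
Both theorems rest on a formula for the entropy. Let $D$ be the closed unit disk of $\C_p$. After a scaling, any polynomial $f$ of degree at least $2$ satisfies $f^{-1}(D)\subset D$. For $\theta>0$ and $w\in D$, put
$$Z_n(\theta,w)=\sum_{f^n(z)=w}|(f^n)'(z)|^\theta,\qquad
P_f(\theta)=\lim_{n\to\infty}\frac1n\log\sup_{w\in D}Z_n(\theta,w).$$
The limit exists because the supremum is submultiplicative in $n$.

\begin{theorem}\label{formula}
Let $f\in\C_p[z]$ have degree at least $2$ and satisfy $f^{-1}(D)\subset D$. Then $\htop(f)\leq P_f(\theta)$ for all $0<\theta\leq1$. Equality holds at $\theta\in(0,1)$ if $P_f$ is differentiable at $\theta$ with $P_f'(\theta)=0$, and if some point $w$ with orbit in $D$ satisfies
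\begin{equation}\label{good point}
\liminf_{n\to\infty}\frac1n\log|(f^n)'(w)|>0,\qquad
\limsup_{n\to\infty}\frac1n\log Z_n(\theta,w)=P_f(\theta).
\end{equation}
\end{theorem}

The idea that leads from this formula to Theorem \ref{main} comes from DeMarco and Ghioca \cite[Theorem 1.3 and Proposition 6.1]{DG}. They write a local canonical height as a binary series whose digits record the itinerary of a point. By constructing points with prescribed itineraries, they obtain every value in an interval. Entropy is attached to a map and not to a point, so we prescribe the itineraries of critical values. The resulting series has a small ratio, and a single itinerary leaves gaps. We therefore compose many maps, each with its own critical value.

Several other ingredients have precedents. Benedetto \cite{Ben1} used the local contraction caused by wild ramification to construct wandering domains. Rivera-Letelier \cite{RL} steered critical orbits by parameters in $\Q_p$. The matrix in Section \ref{values} plays the part of a kneading matrix \cite{MT}, and the final choice of digits imitates the greedy algorithm for $\beta$-expansions \cite{Parry}. The lower bound in Theorem \ref{formula} uses the standard exponential tilting argument for large deviations.

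\subsection{Algebraic coefficients?}
The coefficients in Theorem \ref{main} are obtained by a limiting process, and the entropies in Theorem \ref{rational} are logarithms of algebraic numbers. We do not know the answer to the following question, nor the smallest possible $h_p$.

\begin{question}
Can $e^{\htop(f)}$ be transcendental when the coefficients of $f$ are algebraic over $\Q$?
\end{question}

\section{Notation}

\subsection{Disks}\label{disks}
We normalize $|p|=1/p$ and write $D(a,r)=\{z\in\C_p:|z-a|\leq r\}$. Preimages are always counted with multiplicity. The following standard facts can be found in \cite{Ben2}.

Let $f(a+h)=\sum a_ih^i$ be a nonconstant polynomial, and put $s=\max_{i\geq1}|a_i|r^i$. Then $f$ maps the closed disk of radius $r$ about $a$ onto the closed disk of radius $s$ about $a_0$, and likewise for open disks. In particular $|f'(a)|\,r\leq s$. The degree of $f$ on the open disk is the least index $i\geq 1$ attaining the maximum. If the maximum is attained only at $i=1$, then $f$ is a \emph{similarity} on $D(a,r)$: it is a bijection onto its image and multiplies all distances by $|a_1|$.

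The preimage of a disk is a finite disjoint union of disks, called its \emph{components}. They are exactly the disks that $f$ maps onto the given one.

We fix a monic quadratic $Q\in\Z[z]$ that is irreducible modulo $p$, with roots $\alpha,\alpha'\in\C_p$. The points $0,1,\alpha,\alpha'$ are at mutual distance $1$. The polynomial $Q$ maps the residue class of each of its roots isometrically onto $\{|z|<1\}$.

\subsection{Entropy}
Topological entropy is defined by open covers, and $\htop(f^n)=n\,\htop(f)$. We use one result of \cite{FRL1}: the entropy of $f$ on $\bP^1$ equals the entropy of its restriction to the Berkovich Julia set $J(f)$. For a polynomial, $J(f)$ is the boundary of the set of points of $\bP^1$ that do not tend to $\infty$.

\subsection{Positive matrices}\label{PF}
By the Perron--Frobenius theorem \cite{Seneta}, the spectral radius of a matrix with positive entries is a simple eigenvalue. It is an analytic function of the entries. If $u$ and $v$ are positive left and right eigenvectors, its derivative with respect to the $(i,j)$ entry is
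\begin{equation}\label{PF derivative}
\frac{u_iv_j}{\sum_l u_lv_l}>0.
\end{equation}
For a circulant matrix of size $k$, the vectors $u$ and $v$ are constant and this derivative is $1/k$.

\section{Computing the entropy}

This section contains the proof of Theorem \ref{formula}. Let $f$ be a polynomial of degree at least $2$ with $f^{-1}(D)\subset D$.

\subsection{Counting disks}
Call the components of $f^{-n}(D)$ the disks of \emph{level} $n$, and let $\nu_n$ be their number.

\begin{lemma}\label{count}
For every $m\geq1$,
$$\frac1m\log\nu_m\leq\htop(f)\leq\limsup_{n\to\infty}\frac1n\log\nu_n.$$
\end{lemma}

\begin{proof}
We work with the corresponding closed Berkovich disks. All zeros of $f$ lie in $D$, and $|f(z)|>1$ for $|z|>1$. Hence $|f(z)|\geq|z|^2$ for $|z|>1$. So the set $\mathcal K$ of non-escaping points is the intersection of the preimages of the unit disk.

The disks of level $m$ are compact and disjoint, and $f^m$ maps each of them over all of them. Thus $f^m|\mathcal K$ has the full shift on $\nu_m$ symbols as a factor. This gives the first inequality.

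A nested sequence of disks, one of each level, intersects in a point or in a closed Berkovich disk contained in $\mathcal K$. In the second case, all points of the disk except its boundary point are interior to $\mathcal K$. In both cases the intersection contains at most one point of $J(f)$. The disks of each level partition $J(f)$ into closed and open sets. By compactness, any open cover $\mathcal U$ of $J(f)$ is refined by the partition of some level $m$. The partition of level $m+n$ then refines $\bigvee_{i\leq n}f^{-i}\mathcal U$. This gives the second inequality.
\end{proof}

\subsection{The upper bound}
Fix $n$ and $0<\theta\leq1$. The residue field is infinite, so we can choose $w\in D$ such that the open disk $W=\{|z-w|<1\}$ contains no critical value of $f^n$. Let $W'$ be a component of $f^{-n}(W)$, of radius $r\leq1$, on which $f^n$ has degree $\delta$. It contains $\delta$ preimages of $w$.

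Let $z$ be one of them, and write $f^n(z+h)=w+\sum_{i\geq1} a_ih^i$. Then $|a_\delta|r^\delta=1$. Since $(f^n)'$ has no zero in $W'$, its constant term dominates, and
$$|(f^n)'(z)|=|a_1|\geq|\delta a_\delta|\,r^{\delta-1}=|\delta|/r\geq1/\delta.$$
Therefore $W'$ contributes at least $\delta^{1-\theta}\geq1$ to $Z_n(\theta,w)$. Every disk of level $n$ contains such a component, so $\nu_n\leq Z_n(\theta,w)$. Lemma \ref{count} gives $\htop(f)\leq P_f(\theta)$.

\subsection{The lower bound}
Now assume that $P_f'(\theta)=0$ and that $w$ satisfies \eqref{good point}. Put $P=P_f(\theta)$ and $S_n(t)=\sup_{y\in D}Z_n(t,y)$. Fix $\eps>0$, and choose $\eta>0$ with $\theta\pm\eta\in(0,1)$ and $P_f(\theta\pm\eta)\leq P+\eta\eps/4$. There is a constant $C$ such that
$$S_n(t)\leq Ce^{n(P+\eta\eps/2)}\qquad\text{for all } n\geq 0 \text{ and }t\in\{\theta-\eta,\theta,\theta+\eta\}.$$

For $z\in f^{-n}(w)$ and $0\leq j\leq n$, let $y_j=f^{n-j}(z)$ and $\Delta_j=|(f^j)'(y_j)|$. Call $z$ \emph{balanced} if $e^{-\eps n}\leq\Delta_j\leq e^{\eps n}$ for all $j$. If one of these inequalities fails at $j$, then $\Delta_j^\theta\leq e^{-\eta\eps n}\Delta_j^{\theta\pm\eta}$ for the appropriate sign. Grouping the points $z$ according to $y_j$, we see that the unbalanced points contribute at most
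$$e^{-\eta\eps n}\sum_{j=1}^n\big(S_j(\theta-\eta)+S_j(\theta+\eta)\big)S_{n-j}(\theta)\leq2nC^2e^{n(P-\eta\eps/2)}$$
to $Z_n(\theta,w)$. By \eqref{good point}, $Z_n(\theta,w)\geq e^{n(P-\eta\eps/4)}$ for infinitely many $n$. Each balanced point is a simple preimage and contributes at most $e^{\eps n}$. So for infinitely many $n$ there are at least $e^{n(P-2\eps)}$ balanced points.

Choose $\chi>0$ smaller than the first limit in \eqref{good point}, and put $m=\lceil4\eps n/\chi\rceil$. Let $B=D(w,r)$ be the disk of level $m$ containing $w$. For large $n$,
$$r\leq|(f^m)'(w)|^{-1}\leq e^{-4\eps n}.$$
Let $A$ be the largest absolute value of a coefficient of $f$. For $y\in D$, the map $f$ is a similarity on every disk about $y$ of radius less than $|f'(y)|/A$. If $z$ is balanced and $n$ is large, then
$$r/\Delta_j\leq e^{-3\eps n}<e^{-2\eps n}/A\leq|f'(y_j)|/A\qquad(1\leq j\leq n),$$
because $|f'(y_j)|=\Delta_j/\Delta_{j-1}$. Hence $f$ maps $D(y_j,r/\Delta_j)$ bijectively onto $D(y_{j-1},r/\Delta_{j-1})$.

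It follows that $D(z,r/\Delta_n)$ is a component of $f^{-n}(B)$. It is thus a disk of level $n+m$, and it contains no other preimage of $w$. So $\nu_{n+m}\geq e^{n(P-2\eps)}$ for infinitely many $n$, and Lemma \ref{count} gives
$$\htop(f)\geq\frac{P-2\eps}{1+4\eps/\chi}.$$
Letting $\eps\to0$ proves Theorem \ref{formula}. \qed

\section{Examples over the rationals}

Here we prove Theorem \ref{rational}. Put $\ell=9$ if $p\neq3$ and $\ell=11$ if $p=3$, and let
$$f(z)=p^{-4p}(z-1)^pQ(z)^{p\ell}.$$
The set $f^{-1}(D)$ consists of $D(1,p^{-4})$, on which $f$ has degree $p$, and the two disks of radius $p^{-4/\ell}$ about $\alpha$ and $\alpha'$, on each of which it has degree $p\ell$. All three disks lie in $\{|z|=1\}$.

From $f'/f=p/(z-1)+p\ell\,Q'/Q$ and $p\nmid\ell$, we find that $|f'|=p^3|f|^{1-1/p}$ on the first disk and $|f'|=p^{4/\ell-1}|f|^{1-1/(p\ell)}$ on the other two. Consequently
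$$Z_n(\theta,w)\leq\Phi(\theta)^n,\qquad \Phi(\theta):=p\cdot p^{3\theta}+2p\ell\cdot p^{(4/\ell-1)\theta},$$
for all $w\in D$, with equality when $|w|=1$. So $P_f=\log\Phi$. The first disk maps onto a strictly larger disk containing it, so it contains a fixed point $w$. The multiplier there has absolute value $p^3$, and $w$ satisfies \eqref{good point} for every $\theta$.

Set $y=p^{\theta/\ell}$. If $p\neq3$, then $\Phi=p(y^{27}+18y^{-5})$, whose derivative vanishes when $y^{32}=10/3$. There $p^\theta=(10/3)^{9/32}$ lies between $1$ and $2$, so $0<\theta<1$. Theorem \ref{formula} gives
$$e^{\htop(f)}=\frac{64p}{3}\left(\frac3{10}\right)^{5/32}.$$
The $32$nd power of this number is rational with negative $3$-adic valuation.

If $p=3$, then $\Phi=3(y^{33}+22y^{-7})$, whose derivative vanishes when $y^{40}=14/3$. Again $0<\theta<1$, and $e^{\htop(f)}=80\,(3/14)^{7/40}$. The $40$th power of this number is rational with negative $7$-adic valuation. In neither case is $e^{\htop(f)}$ an algebraic integer. \qed

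\section{Every large value}\label{values}

We now deduce Theorem \ref{main} from a more technical statement, whose proof occupies Section \ref{itineraries}. Put $q=p^2$, choose $N\in\{149,151\}$ different from $p$, and set
$$\kappa_*=p^{28},\qquad\kappa_+=p^6,\qquad\kappa_-=p^{29/N-1},$$
$$L(\theta)=q\big(5\kappa_+^\theta+2N\kappa_-^\theta\big),\qquad M(\theta)=L(\theta)+q\kappa_*^\theta.$$
Let $\Omega=\{(x,\theta):\theta>0,\ 0<x<1/L(\theta)\}$ and $\gamma=x\kappa_+^{\theta/q}$. On $\Omega$ we have $x\leq\gamma\leq1/5$.

Given $k\geq1$, an \emph{array} is a family $\omega=(\omega_{j,m})$ of digits in $\{0,1\}$, indexed by $j\in\Z/k\Z$ and $m\geq1$. We write $\|B\|$ for the sum of the entries of a nonnegative matrix $B$.

\begin{prop}\label{family}
Fix $k\geq1$. For each array $\omega$ there are a polynomial $F_\omega\in\Q_p[z]$ of degree $(q(2N+6))^k$, with $F_\omega^{-1}(D)\subset D$, and a positive $k\times k$ matrix $K_\omega(x,\theta)$, analytic on $\Omega$, with the following properties.
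\begin{enumerate}
\item We have
$$K_\omega=K_0+\sum_{j,m}\omega_{j,m}\,\gamma^mE_{j,m}.$$
Here $K_0$ is circulant. The $E_{j,m}$ are nonnegative matrices, continuous on $\Omega$ and independent of $\omega$, and $\|E_{j,m}\|=E(x,\theta)>0$ does not depend on $j$ or $m$.
\item The spectral radius $\varrho_\omega(x,\theta)$ of $K_\omega$ is strictly increasing in $x$. It equals $1$ at a point $x_\omega(\theta)$ that is differentiable in $\theta$ and satisfies $1/M(\theta)\leq x_\omega(\theta)<1/L(\theta)$.
\item We have $P_{F_\omega}(\theta)=-k\log x_\omega(\theta)$, and there is a point with $F_\omega$-orbit in $D$ satisfying \eqref{good point} for all $\theta>0$.
\end{enumerate}
\end{prop}

\subsection{The entropy of $F_\omega$}
Define $\theta_1\in(0,1)$ by $p^{\theta_1}=e^{1/20}$. Since $1-29/N>4/5$,
$$M(\theta_1)/q\leq e^{7/5}+5e^{3/10}+2Ne^{-1/25}<2N.$$
Indeed, $e^{7/5}+5e^{3/10}<11$, while $298(1-e^{-1/25})>11$. On the other hand, $L(1)\geq320q>2Nq$ and $L(0)=(2N+5)q$. Fix $\theta_0\in(0,\theta_1)$ with $L(\theta_0)>2Nq$, and let $I=[\theta_0,1]$.

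By (2) and (3), $k\log L<P_{F_\omega}\leq k\log M$. So $P_{F_\omega}$ is smaller at $\theta_1$ than at either endpoint of $I$. Its minimum on $I$ is therefore attained at an interior point, where its derivative vanishes. Theorem \ref{formula} gives
\begin{equation}\label{H}
H(\omega):=\htop(F_\omega)=\min_{\theta\in I}\big(-k\log x_\omega(\theta)\big).
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Fix an integer $k\geq4\max_IM$. Let $x_0(\theta)$ correspond to the zero array, and consider the compact set
$$\mathcal N=\{(x,\theta):\theta\in I,\ 1/M(\theta)\leq x\leq x_0(\theta)\}\subset\Omega.$$
On $\mathcal N$ we have $k\gamma\geq4$. Since $K_\omega\geq K_0$ entry by entry, $\mathcal N$ contains the graph of every $x_\omega$ over $I$.

By (1), $\varrho_\omega(x,\theta)$ is jointly continuous in $(x,\theta)\in\mathcal N$ and $\omega$, for the product topology on arrays. The root $x_\omega(\theta)$ is unique, so by compactness it is jointly continuous too. Hence $H$ is continuous. Also, \eqref{H} shows that $H(\omega')\geq H(\omega)$ whenever $\varrho_{\omega'}\geq\varrho_\omega$ on $\mathcal N$.

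From now on we consider only arrays with $\omega_{j,m}=0$ for $m<m_0$. As $m_0\to\infty$, the matrices $K_\omega$ tend uniformly on $\mathcal N$ to the circulant matrix $K_0$. Fix $m_0$ so large that, at each point of $\mathcal N$, the derivatives \eqref{PF derivative} lie between $1/(2k)$ and $2/k$ throughout the convex hull of these matrices. Suppose that $K_{\omega'}-K_\omega=B^+-B^-$ with $B^\pm$ nonnegative. Integrating along the segment from $K_\omega$ to $K_{\omega'}$ gives
\begin{equation}\label{compare}
\varrho_{\omega'}-\varrho_\omega\geq\frac{\|B^+\|}{2k}-\frac{2\|B^-\|}{k}.
\end{equation}

List the positions $(j,m)$ with $m\geq m_0$ in order of increasing $m$, so that an array becomes a binary sequence. We claim that, for every finite word $\pi$,
\begin{equation}\label{overlap}
H(\pi\,0\,1^\infty)\geq H(\pi\,1\,0^\infty).
\end{equation}
Let $(j,m)$ be the position following $\pi$. Passing from $\pi10^\infty$ to $\pi01^\infty$ removes one term, with $\|B^-\|=\gamma^mE$. It adds all later terms, including the $k$ terms with index $m+1$. So $\|B^+\|\geq k\gamma^{m+1}E\geq4\|B^-\|$, and \eqref{compare} proves the claim.

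Let $h_1=H(0^\infty)$ and $h_2=H(1^\infty)$. The spectral radius is strictly increasing in each entry, so $x_{1^\infty}(\theta)<x_0(\theta)$ on $I$. Hence $0\leq h_1<h_2$.

Given $h\in[h_1,h_2]$, we choose digits one at a time so that the word $\pi$ chosen so far satisfies
$$H(\pi0^\infty)\leq h\leq H(\pi1^\infty).$$
If $h\geq H(\pi10^\infty)$, append $1$. Otherwise append $0$, which is permitted by \eqref{overlap}. The resulting array has $H(\omega)=h$ by continuity.

Thus every number in $[h_1,h_2]$ is the entropy of a polynomial in $\Q_p[z]$ of degree $(q(2N+6))^k$. Iterates of these polynomials realize every number in $\bigcup_{n\geq1}[nh_1,nh_2]$, and this union contains a half-line. \qed

\section{Critical itineraries}\label{itineraries}

It remains to prove Proposition \ref{family}. We keep the constants of Section \ref{values} and write $\beta=(1-1/q)\theta$.

\subsection{The basic maps}
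Let
$$g(z)=p^{-30}\prod_a(z-a)\in\Q[z],$$
where $a$ runs over the following $2N+6$ points.
\begin{itemize}
\item The point $0$. It is at distance $1$ from all the others, so $|g'(0)|=p^{30}$.
\item The five \emph{expanding} roots
$$1,\quad1+p^7,\quad1+p^5,\quad1+p^5+p^6\alpha,\quad1+p^5+p^6\alpha'.$$
The first two are at distance $p^{-7}$, the last three are at mutual distance $p^{-6}$, and the two groups are at distance $p^{-5}$. All five have $|g'(a)|=p^8$.
\item The $2N$ \emph{contracting} roots, which are the zeros of $Q^N-p^{29}$. There are $N$ of them in each of the residue classes of $\alpha$ and $\alpha'$, at mutual distance $p^{-29/N}$. They have $|g'(a)|=p^{1+29/N}$.
\end{itemize}
In each case $1/|g'(a)|$ is less than the distance from $a$ to the other roots. So $g$ is a similarity from the \emph{piece} $X_a=D(a,1/|g'(a)|)$ onto $D$, and $g^{-1}(D)$ is the disjoint union of the pieces. We write $X_*$ for the piece containing $0$.

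For $c\in X_*$, the polynomial $g^q+c$ has the same preimage of $D$ as $g$, and it has degree $q$ on each piece. For $z$ in a piece,
\begin{equation}\label{derivative}
|(g^q+c)'(z)|=\kappa(z)\,|g(z)^q|^{1-1/q}.
\end{equation}
Here $\kappa(z)=p^{-2}|g'(z)|$ equals $\kappa_*$ on $X_*$, equals $\kappa_+$ on the expanding pieces, and equals $\kappa_-$ on the contracting pieces. Throughout this section, $g^q$ denotes a power and not an iterate.

Let $U=D(1,p^{-5})$ and $V=D(1,p^{-3})$. The pieces that meet $U$ are the five expanding ones, and they are contained in $U$. By the binomial theorem, $y\mapsto y^q$ is a similarity from $V$ onto $U$ with ratio $p^{-2}$.

Let $Y_*$, $Y_0$ and $Y_1$ be the preimages of $V$ under $g$ in the pieces of the roots $0$, $1+p^5$ and $1$, respectively. For every $c\in X_*$, the map $g^q+c$ is a similarity from each of these three disks onto $U$. Its ratio is $\kappa_*$ on $Y_*$ and $\kappa_+$ on $Y_0$ and $Y_1$. The three disks are Galois invariant, so the inverse of $g^q$ on each of them sends $U\cap\Q_p$ into $\Q_p$.

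\subsection{Prescribing the itineraries}
Fix $k$ and an array $\omega$. Put $Y_{j,0}=Y_*$, and $Y_{j,m}=Y_{\omega_{j,m}}$ for $m\geq1$.

\begin{lemma}\label{realize}
There are points $c_{j,m}\in Y_{j,m}\cap\Q_p$, for $j\in\Z/k\Z$ and $m\geq0$, such that the polynomials $f_j=g^q+c_{j,0}$ satisfy
$$f_{j+m+1}(c_{j,m})=c_{j,m+1}.$$
\end{lemma}

\begin{proof}
Let $\phi_{j,m}:U\to Y_{j,m}$ be the inverse of $g^q$. The equations to be solved are
$$c_{j,m}=\phi_{j,m}(c_{j,m+1}-c_{j+m+1,0}).$$
The right side defines a self-map of the nonempty complete space $\prod_{j,m}(Y_{j,m}\cap\Q_p)$ with the supremum metric. It contracts distances by a factor of $p^{-6}$ or less, so it has a fixed point.
\end{proof}

Write $c_j=c_{j,0}$, and define
$$F_\omega=f_k\circ\cdots\circ f_1\in\Q_p[z].$$
This polynomial has the stated degree, and $F_\omega^{-1}(D)\subset D$.

A \emph{path} of length $n$ from \emph{phase} $j$ is a sequence $z_0,\dots,z_n$ in $D$ with $z_l=f_{j+l}(z_{l-1})$. It ends at phase $j+n$. The points $z_0,\dots,z_{n-1}$ all lie in pieces. By \eqref{derivative}, the derivative along the path, in absolute value and raised to the power $\theta$, is
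\begin{equation}\label{path weight}
\prod_{l=0}^{n-1}\kappa(z_l)^\theta\,|z_{l+1}-c_{j+l+1}|^\beta.
\end{equation}
Note that $|z-c_i|=1$ for every $z$ in a piece other than $X_*$. Note also that the sum of $\kappa(z)^\theta$ over the preimages $z$ of a point of $D$ under $f_i$ is $M$, and that it is $L$ if we omit the preimages in $X_*$.

\subsection{Excursions}
An \emph{excursion} from phase $j$ is a path of length $n\geq1$ with $z_0\in X_*$ and $z_1,\dots,z_{n-1}\notin X_*$. Its \emph{weight} is
$$|z_0-c_j|^\beta\prod_{l=0}^{n-1}\kappa(z_l)^\theta.$$
The total weight of the excursions of length $n$ from phase $j$ to a given $w\in D$ is at most $ML^{n-1}$. We need its exact value when $w$ is \emph{remote}, by which we mean $|w-1|=1$. All points of $X_*$ and of the contracting pieces are remote.

Put $\Lambda_0=1$, and $\Lambda_m=\kappa_*\kappa_+^{m-1}$ for $m\geq1$. Put also
$$\sigma=\sum_{\zeta^q=1}|\zeta-1|^\beta,\qquad R_1=q,\qquad
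R_i=\big(5q\kappa_+^\theta\sigma+2Nq^2\kappa_-^\theta\big)L^{i-2}\quad(i\geq2).$$

\begin{lemma}\label{excursions}
For remote $w$, the total weight of the excursions of length $n$ from phase $j$ to $w$ is
\begin{multline*}
b_{j,n}=\kappa_*^\theta p^{-30\beta}R_n+\sum_{m=1}^{n-1}\Lambda_m^{\theta/q}\kappa_+^\theta\Big(p^{-8\beta}R_{n-m}\\
+q\,p^{-5\beta}\big(2+2p^{-\beta}+\omega_{j,m}(1-p^{-\beta})^2\big)L^{n-m-1}\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Given an excursion, let $m$ be the first index with $z_m\notin Y_{j,m}$. If $z_l\in Y_{j,l}$, then $z_{l+1}\in U$. Since $w\notin U$, we have $m\leq n-1$.

For given $m$, the excursion is determined by its tail $z_m,\dots,z_n$. When $m\geq1$, every tail with $z_m\in U\setminus Y_{j,m}$ and $z_{m+1},\dots,z_{n-1}\notin X_*$ occurs exactly once. The first $m$ maps act as similarities on the disks $Y_{j,l}$, so
$$\Lambda_m|z_0-c_j|=|z_m-c_{j,m}|=\dist(z_m,Y_{j,m}).$$
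As $\theta-\beta=\theta/q$, the weight of the excursion is
$$\Lambda_m^{\theta/q}\,\dist(z_m,Y_{j,m})^\beta\prod_{l=m}^{n-1}\kappa(z_l)^\theta.$$
There are two cases.

\smallskip\noindent
{\bf Case (1):} $z_m$ lies in the piece $X_a$ containing $Y_{j,m}$. This always holds for $m=0$. Then
$$\dist(z_m,Y_{j,m})=\dist(y,V)/|g'(a)|,$$
where $y=g(z_m)$ runs over the $q$th roots of $z_{m+1}-c_{j+m+1}$ that are not in $V$.

If $z_{m+1}\in U$, then these roots are $\zeta y_0$, with $y_0\in V$ and $\zeta^q=1$, $\zeta\neq1$. Since $|\zeta-1|\geq p^{-1}$, the sum of $\dist(y,V)^\beta$ is $\sigma$. Otherwise $z_{m+1}$ is $w$ or lies in a contracting piece, so it is remote. Then all $q$ roots are at distance $1$ from $V$, and the sum is $q$.

Summing over $z_{m+1},\dots,z_{n-1}$ with the factors $\kappa(z_l)^\theta$ gives $R_{n-m}$. This accounts for the terms of $b_{j,n}$ that involve $R$.

\smallskip\noindent
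{\bf Case (2):} $m\geq1$, and $z_m$ lies in one of the other four expanding pieces $X_{a'}$. Then $\dist(z_m,Y_{j,m})=|a'-a|$. Each of these pieces contains $q$ preimages of $z_{m+1}$, and the later points contribute $L^{n-m-1}$. Finally,
$$\sum_{a'}|a'-a|^\beta=\begin{cases}
p^{-5\beta}(2+2p^{-\beta})&\text{if }\omega_{j,m}=0,\\
p^{-5\beta}(3+p^{-2\beta})&\text{if }\omega_{j,m}=1.
\end{cases}$$
The difference is $p^{-5\beta}(1-p^{-\beta})^2$, which gives the remaining terms.
\end{proof}

\subsection{Proof of Proposition \ref{family}}
Define the matrix $K_\omega$, indexed by $\Z/k\Z$, by
$$(K_\omega)_{j,j'}=\sum_{\substack{n\geq1\\ j+n\equiv j'}}b_{j,n}\,x^n.$$
Its entries are positive. Since $\kappa_+^{\theta/q}<L$, Lemma \ref{excursions} shows that the series converge locally uniformly in a complex neighborhood of $\Omega$. So the entries are analytic.

For the zero array, $b_{j,n}$ does not depend on $j$, and $K_0$ is circulant. The digit $\omega_{j,m}$ adds a nonnegative matrix whose entries sum to $\gamma^mE$, where
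$$E=q\,p^{-5\beta}(1-p^{-\beta})^2\,\kappa_+^\theta\,(\kappa_*/\kappa_+)^{\theta/q}\,\frac{x}{1-Lx}.$$
This proves (1).

By \eqref{PF derivative}, $\partial\varrho_\omega/\partial x>0$. The row sums of $K_\omega$ tend to $0$ as $x\to0$. They tend to $\infty$ as $x\to1/L$, because of the term $R_n$ in $b_{j,n}$. So there is a unique root $x_\omega(\theta)<1/L(\theta)$ of $\varrho_\omega=1$, and it is differentiable by the implicit function theorem.

Let $T_n(w)$ be the sum of \eqref{path weight} over all paths of length $n$ that end at $w$ at phase $0$. For the map $F_\omega$ we have $Z_n(\theta,w)=T_{kn}(w)$. Summing over the first point of a path shows that
\begin{equation}\label{one step}
T_{n+1}(w)\leq M\,T_n(w).
\end{equation}

Cut a path at every time $0<l<n$ with $z_l\in X_*$. The initial segment has some length $i\geq1$, and its total weight is $ML^{i-1}$ whatever its endpoint. The other segments are excursions. The product of all these weights is \eqref{path weight}, apart from the last factor $|w-c_0|^\beta\leq1$. Every excursion except possibly the last ends in $X_*$, hence at a remote point.

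If $w$ lies in a contracting piece, then $w$ is remote too and $|w-c_0|=1$. Lemma \ref{excursions} then gives, for $0<x<1/L$,
$$\sum_{n\geq1}T_n(w)x^n=\frac{Mx}{1-Lx}\sum_{r\geq0}\sum_j(K_\omega^r)_{j,0}.$$
This converges exactly when $\varrho_\omega<1$, so its radius of convergence is $x_\omega(\theta)$.

For arbitrary $w\in D$, we bound the total weight of the last excursion by $ML^{i-1}$, where $i$ is its length. This yields
$$\sum_{n\geq1}\sup_{w\in D}T_n(w)\,x^n\leq\frac{Mx}{1-Lx}\Big(1+\frac{Mx}{1-Lx}\sum_{r\geq0}\|K_\omega^r\|\Big),$$
which is finite for $x<x_\omega(\theta)$.

By \eqref{one step}, restricting $n$ to multiples of $k$ does not change either growth rate. Hence $P_{F_\omega}(\theta)=-k\log x_\omega(\theta)$, and the second condition of \eqref{good point} holds at every point of a contracting piece. The inequality \eqref{one step} also gives $x_\omega(\theta)\geq1/M(\theta)$, which completes (2).

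Finally, choose $w$ in a contracting piece with $f_1(w)=c_{0,1}$. By Lemma \ref{realize}, the rest of its path stays in $Y_0\cup Y_1$. So $|(F_\omega^n)'(w)|=\kappa_-\kappa_+^{kn-1}$, and the first condition of \eqref{good point} holds as well. This proves (3). \qed

\end{document}
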